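\documentclass[11pt]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\val}{\mathrm{val}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\sgn}{\mathrm{sign}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\title{Hardness of Coloring $2$-Colorable $3$-Uniform Hypergraphs\\ with $(\log N)^{1-\varepsilon}$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\varepsilon>0$, we prove by a deterministic reduction that coloring a $2$-colorable $3$-uniform hypergraph on $N$ vertices with $(\log N)^{1-\varepsilon}$ colors is quasi-NP-hard. The previous exponents, due to Bhangale, KM, and Rubin-Toles, were $1/8$ for deterministic reductions and $1/4$ for randomized ones. We also prove NP-hardness for $\Omega(\sqrt{\log N/\log\log N})$ colors. Under $\mathrm{P}\neq\mathrm{NP}$ alone, hardness was known only for a constant number of colors.
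\end{abstract}

\section{Introduction}

In a \emph{$3$-uniform} hypergraph, every hyperedge is a set of three vertices. The hypergraph is \emph{$c$-colorable} if its vertices can be given $c$ colors so that every hyperedge sees at least two of them. We ask how many colors an efficient algorithm needs when its input has $N$ vertices and is promised to be $2$-colorable.

Krivelevich, Nathaniel, and Sudakov~\cite{KNS01} showed that $\widetilde{O}(N^{1/5})$ colors suffice. In the other direction, Dinur, Regev, and Smyth~\cite{DRS05} proved NP-hardness for every constant number of colors and quasi-NP-hardness for $\Omega((\log\log N)^{1/3})$ colors. Their proof combines the layered PCP of~\cite{DGKR05} with the chromatic number of Kneser graphs. Recently, Bhangale, KM, and Rubin-Toles~\cite{BKR26} replaced each Kneser graph in that reduction by a small sample of Schrijver graphs~\cite{Sch78}. This gave quasi-NP-hardness for $\Omega((\log N)^{1/4})$ colors under randomized reductions, and for $\Omega((\log N)^{1/8})$ colors under deterministic ones. They left open whether the constant bound can be improved assuming only $\mathrm{P}\ne\mathrm{NP}$.

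More is known for larger hyperedges. For $2$-colorable $4$-uniform hypergraphs, following~\cite{GHS02,Sak14}, Bhangale~\cite{Bha18} obtained quasi-NP-hardness for $\Omega(\log N/\log\log N)$ colors and NP-hardness for $(\log N)^{\delta}$ colors, with some $\delta>0$. Quasi-NP-hardness for $2^{(\log N)^{\Omega(1)}}$ colors holds at uniformity $12$ by Khot and Saket~\cite{KS14}, and at uniformity $8$ by Varma~\cite{Var15}. The recent NP-hardness theorems for $4$-to-$1$ games~\cite{FMW26} and for coloring $3$-colorable graphs~\cite{Ope26} concern fixed constant parameters, and we do not use them.

Our main theorem brings the exponent for $3$-uniform hypergraphs arbitrarily close to $1$.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, no polynomial time algorithm colors every $2$-colorable $3$-uniform hypergraph on $N$ vertices with $(\log N)^{1-\varepsilon}$ colors.
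\end{theorem}

The same reduction rules out randomized algorithms unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$. With other parameters it runs in polynomial time. This answers the question of~\cite{BKR26}, with a number of colors that exceeds both of their bounds.

\begin{theorem}\label{thm:np}
There is a constant $\varepsilon_0>0$ such that, unless $\mathrm{P}=\mathrm{NP}$, no polynomial time algorithm colors every $2$-colorable $3$-uniform hypergraph on $N$ vertices with $\varepsilon_0\sqrt{\log N/\log\log N}$ colors.
\end{theorem}

\subsection{Techniques}

Let $c$ be the number of colors. The reductions of~\cite{DRS05,BKR26} attach to each Label Cover variable a block of Boolean vectors indexed by its labels. A topological theorem finds in each block two almost complementary vectors of the same color $\gamma$. The few labels on which they agree form the decoded list. The hyperedges then forbid $\gamma$ on every vector of a neighboring block that takes the opposite value on the projection of this list. We keep this outline, together with the dichotomy of~\cite{DRS05} between many disjoint projected lists and a few labels that meet them all.

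Two features of those reductions are expensive. First, $\mathrm{poly}(c)$ layers are used to make the two ends of a constraint decode the same color, and this raises the instance size to the power $\mathrm{poly}(c)$. Second, a balanced random vector takes a prescribed value on $c$ labels with probability only $2^{-c}$, so the Label Cover soundness must be exponentially small in $c$. We avoid both costs.

To dispense with layers, we start from a bipartite instance $(U,V,E)$ and build blocks only for $U$. Hyperedges join two blocks whose variables have a common neighbor in $V$. This arrangement is familiar from uniformity four~\cite{GHS02,Bha18}, and it is the collision game used in~\cite{KM26}. Each $u\in U$ fixes one list for \emph{every} color that has one. Call a color \emph{spread} at $v\in V$ if no small set meets all the projections to $v$ of its lists. Given an edge $(u,v)$, we place a $c$-dimensional sphere in the block of $u$ so that the Borsuk--Ulam theorem cannot return a color that is spread at $v$. The color it does return has a list at $u$, and the projection of that list meets a small set depending only on $v$. The closest earlier argument is Wrochna's proof~\cite{Wro22} of the constant-color theorem. It also uses many disjoint sets that forbid some colors to find a monochromatic pair of a new color, but it works with a layered instance.

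To forbid a color cheaply, we apply Borsuk--Ulam to the probabilities of the colors under independent random rounding of a fractional vector. This yields many monochromatic pairs, which may agree with either sign. We show that together they forbid their color on a $1/c^2$ fraction of all sign patterns on the projected list. Polynomially many disjoint lists are then enough: after the sphere is multiplied by a pseudorandom sign vector, no spread color appears anywhere on it. With alphabet size $R$, the hypergraph has $2^{O(c\log^3R)}$ vertices per Label Cover edge, which gives Theorem~\ref{thm:main}.

This argument needs the projections to be injective on the lists, so it uses smooth Label Cover. For Theorem~\ref{thm:np} we start from the PCP of Moshkovitz and Raz~\cite{MR10}, as Bhangale~\cite{Bha18} does, and smoothness is not available. There we round with a single threshold and write the disjoint lists directly into the sphere. The point is to do this so that each vector depends on only $O(c)$ lists, and hence on $O(c^2)$ labels.

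Our blocks consist of vectors with few sign changes, which play the role of the Schrijver graphs in~\cite{Bha18,BKR26}. The parametrization of the sphere comes from necklace splitting~\cite{HR65,AW86}. Both roundings are standard ways of extending a set function continuously, and they appear in consensus halving~\cite{GHIMS22}.

We do not know whether $(\log N)^{1-\varepsilon}$ colors is NP-hard, and our method does not reach $\log N$ colors.

\bigskip
\noindent\textbf{Statement of AI use:} The proofs and the text of this paper were produced by an AI model.

\section{Preliminaries}

Logarithms are to base $2$, and vectors are multiplied coordinatewise. Throughout, $c\ge2$ is an integer and the input size $n$ is sufficiently large.

\subsection{Label Cover}

\begin{definition}[Label Cover]
An instance $\Phi$ consists of a bipartite multigraph $(U,V,E)$ without isolated vertices, a non-empty label set $\Sigma_u$ of size at most $R$ for each $u\in U$, a label set $[L]$ for the vertices of $V$, and a map $\phi_e:\Sigma_u\to[L]$ for each edge $e=(u,v)$. We take $2\le L\le R$. A labeling $A$ satisfies $e$ if $\phi_e(A(u))=A(v)$. The value $\val(\Phi)$ is the largest fraction of edges satisfied by a labeling.

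The instance is \emph{$\eta$-smooth} if, for every $u\in U$ and all distinct $a,a'\in\Sigma_u$, at most an $\eta$ fraction of the edges $e$ at $u$ have $\phi_e(a)=\phi_e(a')$.
\end{definition}

We use two known hardness results. Appendix~\ref{app:lc} explains how these forms follow from the published statements.

\begin{theorem}[\cite{KS14}]\label{thm:smoothlc}
There are constants $C\ge1$ and $0<\alpha<1$, and a deterministic reduction running in time $2^{(\log n)^C}$, with the following property. Put $\delta=2^{-(\log n)^\alpha}$. A 3SAT formula of size $n$ is mapped to a $\delta$-smooth instance $\Phi$ with $|E|,R\le2^{(\log n)^C}$. If the formula is satisfiable then $\val(\Phi)=1$, and otherwise $\val(\Phi)\le\delta$.
\end{theorem}

\begin{theorem}[\cite{MR10,DS14}]\label{thm:nplc}
There is a deterministic polynomial time reduction that maps a 3SAT formula of size $n$ to an instance $\Phi$ with $\log R=O(\sqrt{\log n})$ and $\log L=O(\log\log n)$. If the formula is satisfiable then $\val(\Phi)=1$, and otherwise $\val(\Phi)\le(\log n)^{-4}$.
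\end{theorem}

Both soundness proofs end with the usual passage from lists to labelings.

\begin{lemma}\label{lem:lists}
Let $B_u\subseteq\Sigma_u$ and $T_v\subseteq[L]$ be sets of size at most $b$ and $t$, respectively. If $\phi_e(B_u)\cap T_v\ne\emptyset$ for a $p$ fraction of the edges $e=(u,v)$, then $\val(\Phi)\ge p/(bt)$.
\end{lemma}
\begin{proof}
Give each vertex an independent uniform label from its list, or any label if the list is empty. Each of these edges is satisfied with probability at least $1/(bt)$.
\end{proof}

\subsection{Step Functions and Roundings}

A coordinate $a$ of $y\in[-1,1]^\Sigma$ is \emph{fractional} if $|y_a|<1$. A \emph{rounding} of $y$ is a vector $f\in\pmo^\Sigma$ that equals $y$ on all other coordinates. We use two distributions on the roundings of $y$.
\begin{itemize}
\item Under $\mu_y$, the coordinates are independent and $\Pr[f(a)=1]=(1+y_a)/2$.
\item Under $\nu_y$, we draw one uniform $\tau\in(-1,1)$ and set $f(a)=1$ exactly when $y_a>\tau$.
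\end{itemize}
In either case, changing $y$ to $y'$ moves the distribution by at most $\frac12\sum_a|y_a-y'_a|$ in total variation, so both depend continuously on $y$.

Let $S^c=\{w\in\mathbb{R}^{c+1}:\sum_j|w_j|=1\}$. A map $y$ on $S^c$ is \emph{odd} if $y(-w)=-y(w)$. The Borsuk--Ulam theorem says that every continuous $F:S^c\to\mathbb{R}^c$ has a point with $F(w)=F(-w)$; see~\cite{Mat03}.

\begin{lemma}\label{lem:bu}
Let $y:S^c\to[-1,1]^\Sigma$ be continuous and odd. Let $\cF\subseteq\pmo^\Sigma$ contain every rounding of every $y(w)$, and color $\cF$ with the colors $[c]$. For each choice of $\lambda\in\{\mu,\nu\}$, there are $w\in S^c$ and a color that has probability at least $1/c$ under both $\lambda_{y(w)}$ and $\lambda_{-y(w)}$.
\end{lemma}
\begin{proof}
Let $F_\gamma(w)$ be the probability of color $\gamma$ under $\lambda_{y(w)}$. The map $F=(F_1,\dots,F_c)$ is continuous, so $F(w)=F(-w)$ for some $w$. The coordinates of $F(w)$ sum to $1$, and we take the largest one.
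\end{proof}

Our odd maps come from step functions. A \emph{step function} is a right-continuous map $\sigma:[0,L)\to\pmo$ with finitely many jumps. We identify $h\in\pmo^L$ with the step function equal to $h(b)$ on $[b-1,b)$. For $w\in S^c$, cut $[0,L)$ into consecutive half-open intervals of lengths $L|w_1|,\dots,L|w_{c+1}|$, and let $\sigma_w$ equal $\sgn(w_j)$ on the $j$th interval. Then $\sigma_w$ has at most $c$ jumps, $\sigma_{-w}=-\sigma_w$, and $w\mapsto\sigma_w$ is continuous in the $L^1$ norm.

Fix an edge $e=(u,v)$. For each $b\in[L]$ with a non-empty fiber $\phi_e^{-1}(b)$, split $[b-1,b)$ into equal half-open intervals $I_a$, one for each $a$ in the fiber. Reading these intervals from left to right orders $\Sigma_u$, with the labels of each fiber consecutive. We call this the \emph{$e$-order}. A \emph{sign change} of a sign vector on an ordered set is a pair of consecutive coordinates with different values. Define $\avg_e(\sigma)\in[-1,1]^{\Sigma_u}$ by letting its coordinate $a$ be the average of $\sigma$ over $I_a$. This map is linear in $\sigma$ and continuous in the $L^1$ norm.

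\begin{lemma}\label{lem:steps}
Let $\sigma$ have at most $p$ jumps and let $h\in\pmo^L$. Then $\avg_e(\sigma h)$ has at most $p$ fractional coordinates. Each of its roundings equals $s\cdot(h\circ\phi_e)$ for some $s\in\pmo^{\Sigma_u}$ with at most $2p$ sign changes in the $e$-order.
\end{lemma}
\begin{proof}
Since $\avg_e(\sigma h)=\avg_e(\sigma)\cdot(h\circ\phi_e)$, it is enough to consider $\avg_e(\sigma)$. Its coordinate $a$ is fractional only if $\sigma$ jumps in the interior of $I_a$. Now let $s$ be a rounding, and suppose that $s(a)\ne s(a')$, where $a'$ immediately follows $a$. Then $\sigma$ is not constant on $I_a\cup I_{a'}$. It therefore jumps in the open interval from the left end of $I_a$ to the right end of $I_{a'}$. Each jump lies in at most two such open intervals.
\end{proof}

\subsection{Pseudorandom Masks}

We need the generator of Forbes and Kelley. It is computable in time polynomial in its input and output lengths.

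\begin{theorem}[{\cite[Section 4]{FK18}}]\label{thm:fk}
There is an explicit generator with output length $L$ and seed length $O(\log(LW/\theta)\log^2L)$ that fools, with additive error $\theta$, every oblivious read-once branching program of width $W$, whatever the order in which the program reads its variables.
\end{theorem}

\begin{lemma}\label{lem:masks}
Given $c$, $L$ and $0<\theta<1/2$, one can construct a multiset $\cM\subseteq\pmo^L$ in time $2^{O((c+\log(L/\theta))\log^2L)}$ with the following property. Let $J_1,\dots,J_m\subseteq[L]$ be pairwise disjoint sets of size at most $c$, and let $P_i\subseteq\pmo^{J_i}$ have density at least $1/c^2$. Then
\[
\Pr_{h\in\cM}\bigl[\,h|_{J_i}\notin P_i\text{ for all }i\,\bigr]\le e^{-m/c^2}+\theta .
\]
\end{lemma}
\begin{proof}
The event is decided by a read-once program that scans $J_1,J_2,\dots$ in turn. It stores the bits of the current set and one flag, so width $2^{c+1}$ suffices. For uniform $h$, the event has probability at most $(1-c^{-2})^m$. Let $\cM$ consist of the outputs of the generator of Theorem~\ref{thm:fk} on all seeds.
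\end{proof}

\section{The Reduction}\label{sec:reduction}

The construction takes an instance $\Phi$, the number $c$, and a non-empty family $\cM\subseteq\pmo^L$ of \emph{masks}. It produces a hypergraph $H=H(\Phi,c,\cM)$. Our two theorems use different families $\cM$.

For an edge $e=(u,v)$, let $\cS_e$ be the set of $s\in\pmo^{\Sigma_u}$ with at most $4c$ sign changes in the $e$-order. Such a vector is determined by its first coordinate and the positions of its sign changes, so $|\cS_e|\le2R^{4c}$. For $u\in U$, put
\[
\cF_u=\{\,s\cdot(h\circ\phi_e)\;:\;e\text{ is an edge at }u,\ s\in\cS_e,\ h\in\cM\,\}.
\]

\noindent\textbf{Vertices:} There is a vertex $(u,f,i)$ for every $u\in U$, $f\in\cF_u$ and $i\in[2c+1]$. The index $i$ serves only to keep the three vertices of a hyperedge distinct.

\medskip
\noindent\textbf{Hyperedges:} Let $f,g\in\cF_u$ and $f'\in\cF_{u'}$. The triple $((u,f),(u,g),(u',f'))$ is \emph{admissible} if there are edges $e=(u,v)$ and $e'=(u',v)$ such that, for all $a\in\Sigma_u$ and $a'\in\Sigma_{u'}$,
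\begin{equation}\label{eq:rule}
\phi_e(a)=\phi_{e'}(a')\quad\Longrightarrow\quad f(a),\ g(a),\ f'(a')\text{ are not all equal}.
\end{equation}
We allow $e=e'$, and we allow repeated entries in the triple. Three distinct vertices $(u,f,i_1)$, $(u,g,i_2)$, $(u',f',i_3)$ form a hyperedge whenever the corresponding triple is admissible.

\medskip
The number of vertices satisfies
\begin{equation}\label{eq:size}
N\le2(2c+1)\,|E|\,R^{4c}\,|\cM|,
\end{equation}
and $H$ can be constructed from $\Phi$ and $\cM$ in time polynomial in this bound.

\begin{lemma}[completeness]\label{lem:complete}
For every $\cM$, if $\val(\Phi)=1$ then $H$ is $2$-colorable.
\end{lemma}
\begin{proof}
Let $A$ satisfy all edges, and give $(u,f,i)$ the color $f(A(u))$. For edges $e=(u,v)$ and $e'=(u',v)$ we have $\phi_e(A(u))=A(v)=\phi_{e'}(A(u'))$. By~\eqref{eq:rule}, no hyperedge is monochromatic.
\end{proof}

In the soundness proofs we color the pairs $(u,f)$ instead of the vertices.

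\begin{lemma}\label{lem:pairs}
For every $\cM$, if $H$ is $c$-colorable then there are colorings $\kappa_u:\cF_u\to[c]$, $u\in U$, under which no admissible triple is monochromatic.
\end{lemma}
\begin{proof}
Some color occurs at least three times among the $2c+1$ vertices $(u,f,i)$. Let $\kappa_u(f)$ be such a color. A monochromatic admissible triple would then lift to three distinct vertices of one color, and these form a hyperedge.
\end{proof}

For the rest of this section, set
\[
\theta=\frac1{5cR^{4c}},\qquad m=\lceil c^2\ln(1/\theta)\rceil,\qquad K=m+4c,
\]
and let $\cM$ be the multiset from Lemma~\ref{lem:masks}. Since $L\le R$, we have
\begin{equation}\label{eq:params}
K=O(c^3\log R),\qquad |\cM|\le2^{O(c\log^3R)}.
\end{equation}

\begin{lemma}[soundness]\label{lem:sound}
If $\Phi$ is $c^{-4}$-smooth and $H$ is $c$-colorable, then $\val(\Phi)\ge1/(2c^4K)$.
\end{lemma}
\begin{proof}
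Take the colorings $\kappa_u$ from Lemma~\ref{lem:pairs}. For $u\in U$ and $\gamma\in[c]$, call $y\in[-1,1]^{\Sigma_u}$ a \emph{witness} for $(u,\gamma)$ if
\begin{itemize}
\item $y$ has at most $c$ fractional coordinates,
\item all roundings of $y$ and of $-y$ belong to $\cF_u$, and
\item the color $\gamma$ has probability at least $1/c$ under both $\mu_y$ and $\mu_{-y}$.
\end{itemize}
For every pair $(u,\gamma)$ that has a witness, fix one, and let $B_{u,\gamma}$ be its set of fractional coordinates. Let $B_u$ be the union of these sets over $\gamma$, so that $|B_u|\le c^2$.

Call an edge $e=(u,v)$ \emph{clean} if $\phi_e$ is injective on $B_u$. By smoothness, the fraction of edges at $u$ that are not clean is at most $\binom{c^2}{2}c^{-4}<1/2$. Hence at least half of all edges are clean. For $v\in V$ and $\gamma\in[c]$, define
\[
\cC_{v,\gamma}=\{\,\phi_e(B_{u,\gamma})\;:\;e=(u,v)\text{ is clean and }(u,\gamma)\text{ has a witness}\,\}.
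\]
We first show that each member of $\cC_{v,\gamma}$ forbids $\gamma$ on many sign patterns.

\begin{claim}\label{clm:dense}
For every $J\in\cC_{v,\gamma}$ there is a set $P\subseteq\pmo^J$ of density at least $1/c^2$ with the following property. Let $e'=(u',v)$ be any edge at $v$, let $f'\in\cF_{u'}$, and let $z\in P$. If $f'(a')=z(\phi_{e'}(a'))$ for all $a'\in\phi_{e'}^{-1}(J)$, then $\kappa_{u'}(f')\ne\gamma$.
\end{claim}
\begin{proof}
Write $J=\phi_e(B)$, where $e=(u,v)$ is clean and $B=B_{u,\gamma}$ comes from the witness $y$. Draw $f\sim\mu_y$ and $g\sim\mu_{-y}$ independently. Outside $B$ we have $f=-g$. Define a random $z\in\pmo^J$ by setting, for each $a\in B$,
\[
z(\phi_e(a))=\begin{cases}-f(a)&\text{if }f(a)=g(a),\\ \text{an independent uniform sign}&\text{otherwise.}\end{cases}
\]
This is well defined because $\phi_e$ is injective on $B$. The coordinates of $z$ are independent. Each is uniform, because
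\[
\Pr[f(a)=g(a)=1]=\frac{1+y_a}{2}\cdot\frac{1-y_a}{2}=\Pr[f(a)=g(a)=-1].
\]
Thus $z$ is uniform on $\pmo^J$. With probability at least $1/c^2$, both $f$ and $g$ have color $\gamma$. Let $P$ be the set of values that $z$ takes on this event. Since $z$ is uniform, $P$ has density at least $1/c^2$.

Now let $z\in P$ and $f'$ be as in the statement, and take $f,g$ of color $\gamma$ that can produce $z$. Suppose that $\phi_e(a)=\phi_{e'}(a')$ and $f(a)=g(a)$. Then $a\in B$, and so $f'(a')=z(\phi_e(a))=-f(a)$. Therefore $((u,f),(u,g),(u',f'))$ is admissible, and $f'$ cannot have color $\gamma$.
\end{proof}

Call $\gamma$ \emph{spread} at $v$ if no set of at most $cK$ labels meets every member of $\cC_{v,\gamma}$. For each $\gamma$ that is not spread at $v$, fix such a set $T_{v,\gamma}$. Let $T_v$ be the union of these sets, so that $|T_v|\le c^2K$.

\begin{claim}\label{clm:mask}
For every edge $e=(u,v)$ there is $h\in\cM$ such that none of the vectors $s\cdot(h\circ\phi_e)$, $s\in\cS_e$, has a color that is spread at $v$.
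\end{claim}
\begin{proof}
Fix $s\in\cS_e$ and a color $\gamma$ that is spread at $v$. Choose $J_1,\dots,J_K\in\cC_{v,\gamma}$ one at a time, each disjoint from the union of the earlier ones. This is possible because that union has at most $cK$ elements. Let $P_i$ be the set that Claim~\ref{clm:dense} gives for $J_i$.

The fibers of $\phi_e$ are intervals of the $e$-order, so $s$ is non-constant on at most $4c$ of them. As the $J_i$ are disjoint and $K=m+4c$, we may renumber so that $s$ is constant on $\phi_e^{-1}(b)$ for all $b\in J_1\cup\dots\cup J_m$. For $i\le m$, let $t_i\in\pmo^{J_i}$ record these constants, with the value $1$ at empty fibers.

On $\phi_e^{-1}(J_i)$, the vector $s\cdot(h\circ\phi_e)$ equals $(t_i\cdot h|_{J_i})\circ\phi_e$. By Claim~\ref{clm:dense}, it can have color $\gamma$ only if $h|_{J_i}\notin t_i\cdot P_i$ for all $i\le m$. Each set $t_i\cdot P_i$ has density at least $1/c^2$. Lemma~\ref{lem:masks} therefore gives
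\[
\Pr_{h\in\cM}\bigl[\kappa_u(s\cdot(h\circ\phi_e))=\gamma\bigr]\le e^{-m/c^2}+\theta\le2\theta .
\]
There are at most $2cR^{4c}$ pairs $(s,\gamma)$, and $2cR^{4c}\cdot2\theta=4/5$. Some $h$ avoids all these events.
\end{proof}

Let $e=(u,v)$ be a clean edge, take $h$ from Claim~\ref{clm:mask}, and define
\[
y(w)=\avg_e(\sigma_wh),\qquad w\in S^c .
\]
This map is continuous and odd. By Lemma~\ref{lem:steps}, each $y(w)$ has at most $c$ fractional coordinates, and each of its roundings has the form $s\cdot(h\circ\phi_e)$ with $s\in\cS_e$. Lemma~\ref{lem:bu} with $\lambda=\mu$ gives $w$ and $\gamma$ such that $y(w)$ is a witness for $(u,\gamma)$. The color $\gamma$ appears on a rounding of $y(w)$, so it is not spread at $v$.

The witness fixed earlier for $(u,\gamma)$ may differ from $y(w)$. We need only that it exists, which implies $\phi_e(B_{u,\gamma})\in\cC_{v,\gamma}$. This set meets $T_{v,\gamma}$, and so $\phi_e(B_u)\cap T_v\ne\emptyset$. The conclusion holds for every clean edge. Lemma~\ref{lem:lists} with $p=1/2$, $b=c^2$ and $t=c^2K$ finishes the proof.
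\end{proof}

It remains to choose $c$.

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:main}:} We may assume $\varepsilon<1$. Given a 3SAT formula of size $n$, take $\Phi$ from Theorem~\ref{thm:smoothlc}, set $c=\lceil(\log n)^{3C/\varepsilon}\rceil$, and construct $H$. By~\eqref{eq:size} and~\eqref{eq:params},
\[
\log N=O\bigl(c(\log n)^{3C}\bigr)=O(c^{1+\varepsilon}).
\]
The construction is deterministic and takes time $2^{(\log n)^{O(1)}}$. For large $n$ we have $(\log N)^{1-\varepsilon}=O(c^{1-\varepsilon^2})\le c$.

If the formula is satisfiable, then $H$ is $2$-colorable by Lemma~\ref{lem:complete}. Suppose it is not. Both $c$ and $K$ are polylogarithmic in $n$, so $\delta=2^{-(\log n)^\alpha}$ is smaller than both $c^{-4}$ and $1/(2c^4K)$. By Lemma~\ref{lem:sound}, $H$ is not $c$-colorable. We could therefore decide 3SAT in quasi-polynomial time by running the supposed algorithm on $H$ and checking whether it returns a proper coloring with at most $c$ colors.\qed

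\medskip
The same proof applies with $c=\lfloor2^{(\log n)^\alpha/10}\rfloor$. In that case $c^4K=o(1/\delta)$ and $\log N\le c(\log c)^{O(1)}$. Hence, if 3SAT cannot be solved in time $2^{n^{o(1)}}$, then no polynomial time algorithm achieves $\log N/(\log\log N)^{D}$ colors, for some absolute constant $D$.

\section{NP-Hardness}\label{sec:np}

Smoothness was used to keep two labels of a list from demanding opposite signs at the same projected label. We now round with $\nu$, which makes all labels of a list demand the same sign. A list is then only guaranteed to forbid one pattern, so we choose masks that can match such patterns exactly.

Throughout this section, $\cM$ is the set of all $h\in\pmo^L$ with at most $9c^2$ sign changes. Thus $|\cM|\le2L^{9c^2}$. The sets $\cF_u$ and the hypergraph $H$ are defined from $\cM$ as in Section~\ref{sec:reduction}. The following lemma replaces Claim~\ref{clm:mask}.

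\begin{lemma}\label{lem:sphere}
Let $e=(u,v)$ be an edge and let $\Gamma\subseteq[c]$. Let $J_{\gamma,j}\subseteq[L]$, for $\gamma\in\Gamma$ and $j\in[c+1]$, be pairwise disjoint sets of size at most $2c$. There is a continuous odd map $y:S^c\to[-1,1]^{\Sigma_u}$ such that the following hold for every $w\in S^c$.
\begin{enumerate}
\item[(i)] The vector $y(w)$ has at most $2c$ fractional coordinates, and all its roundings belong to $\cF_u$.
\item[(ii)] For every $\gamma\in\Gamma$ there are $j\in[c+1]$ and $\zeta\in\pmo$ such that $y(w)_a=\zeta$ for all $a\in\phi_e^{-1}(J_{\gamma,j})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We will overwrite $\sigma_w$ on some of the sets $J_{\gamma,j}$. Roughly, color $\gamma$ uses the first $j$ for which $|w_j|$ exceeds a threshold. Different colors get different thresholds, so that few of them switch their choice at the same time.

Put $\beta=1/(c(c+1))$. Let $\psi_\gamma:[0,1]\to[0,1]$ equal $0$ on $[0,(\gamma-1)\beta]$, equal $1$ on $[\gamma\beta,1]$, and be linear in between. Define
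\[
p_{\gamma,j}(w)=\psi_\gamma(|w_j|)\prod_{i<j}\bigl(1-\psi_\gamma(|w_i|)\bigr).
\]
The largest $|w_j|$ is at least $1/(c+1)=c\beta$. Hence there is a first index $j_\gamma$ with $\psi_\gamma(|w_{j_\gamma}|)=1$. We have $p_{\gamma,j_\gamma}(w)>0$, and $p_{\gamma,j}(w)=0$ for $j>j_\gamma$. For $j<j_\gamma$, the number $p_{\gamma,j}(w)$ is positive only if
\[
(\gamma-1)\beta<|w_j|<\gamma\beta .
\]
Each $j$ satisfies this for at most one $\gamma$, and an index maximizing $|w_j|$ satisfies it for none. So at most $|\Gamma|+c$ of the numbers $p_{\gamma,j}(w)$ are positive. Set
\[
t_{\gamma,j}(w)=\frac{p_{\gamma,j}(w)}{\max_ip_{\gamma,i}(w)}\in[0,1].
\]
These functions are continuous and unchanged under $w\mapsto-w$. For each $\gamma\in\Gamma$, some $t_{\gamma,j}(w)$ equals $1$. Consequently, at most $2c$ pairs $(\gamma,j)$ have $t_{\gamma,j}(w)>0$, and at most $c$ pairs have $0<t_{\gamma,j}(w)<1$.

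Let $D_{\gamma,j}(w)$ be the leftmost part of $\bigcup_{b\in J_{\gamma,j}}[b-1,b)$ that has total length $t_{\gamma,j}(w)|J_{\gamma,j}|$, taken as a union of half-open intervals. These sets are pairwise disjoint. Define a step function $\rho_w$ to equal $\sgn(w_j)$ on each $D_{\gamma,j}(w)$, and to equal $\sigma_w$ elsewhere. If $t_{\gamma,j}(w)>0$ then $w_j\ne0$, so this sign is well defined and constant near $w$. The measure of the symmetric difference of $D_{\gamma,j}(w)$ and $D_{\gamma,j}(w')$ tends to $0$ as $w'\to w$. It follows that $w\mapsto\rho_w$ is continuous in $L^1$. Also $\rho_{-w}=-\rho_w$. Therefore
\[
y(w)=\avg_e(\rho_w)
\]
is continuous and odd. Property (ii) holds for any $j$ with $t_{\gamma,j}(w)=1$.

For (i), each jump of $\rho_w$ is a jump of $\sigma_w$ or an endpoint of an interval of some $D_{\gamma,j}(w)$. The set $D_{\gamma,j}(w)$ has at most one non-integer endpoint, and it has none unless $0<t_{\gamma,j}(w)<1$. So $\rho_w$ has at most $2c$ jumps at non-integers. At most $2c$ of the sets $D_{\gamma,j}(w)$ are non-empty, and each consists of at most $2c$ intervals. So $\rho_w$ has at most $c+8c^2\le9c^2$ jumps at integers.

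Write $\rho_w=\sigma h$, where $h$ jumps exactly at the integer jumps of $\rho_w$, and $\sigma$ jumps exactly at the others. Then $h\in\cM$ and $\sigma$ has at most $2c$ jumps. Lemma~\ref{lem:steps} gives (i).
\end{proof}

\subsection{The polynomial time reduction}

Lemmas~\ref{lem:complete} and~\ref{lem:pairs} apply to the present choice of masks. The next lemma holds for every Label Cover instance, smooth or not.

\begin{lemma}[soundness]\label{lem:npsound}
If $H$ is $c$-colorable, then $\val(\Phi)\ge1/(8c^6)$.
\end{lemma}
\begin{proof}
Take the colorings $\kappa_u$ from Lemma~\ref{lem:pairs}. In this proof, a \emph{witness} for $(u,\gamma)$ is a set $B\subseteq\Sigma_u$ of size at most $2c$ for which there are $f,g\in\cF_u$ of color $\gamma$ and a sign $\xi$ satisfying
\begin{equation}\label{eq:witness}
f=g=\xi\ \text{ on }B,\qquad f=-g\ \text{ outside }B .
\end{equation}
Fix a witness $B_{u,\gamma}$ whenever one exists, and let $B_u$ be the union of these sets over $\gamma$. Then $|B_u|\le2c^2$. Define
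\[
\cC_{v,\gamma}=\{\,\phi_e(B_{u,\gamma})\;:\;e=(u,v)\in E\text{ and }(u,\gamma)\text{ has a witness}\,\}.
\]

\begin{claim}\label{clm:constant}
For every $J\in\cC_{v,\gamma}$ there is a sign $\xi$ such that, for every edge $e'=(u',v)$, no $f'\in\cF_{u'}$ of color $\gamma$ is identically $-\xi$ on $\phi_{e'}^{-1}(J)$.
\end{claim}
\begin{proof}
Write $J=\phi_e(B_{u,\gamma})$ with $e=(u,v)$, and take $f,g,\xi$ from~\eqref{eq:witness}. Let $f'$ be identically $-\xi$ on $\phi_{e'}^{-1}(J)$. If $\phi_e(a)=\phi_{e'}(a')$ and $f(a)=g(a)$, then $a\in B_{u,\gamma}$, so $f(a)=\xi$ and $f'(a')=-\xi$. Thus $((u,f),(u,g),(u',f'))$ is admissible, and $f'$ does not have color $\gamma$.
\end{proof}

Call $\gamma$ \emph{spread} at $v$ if no set of at most $4c^3$ labels meets every member of $\cC_{v,\gamma}$. For each other color fix such a set $T_{v,\gamma}$, and let $T_v$ be their union. Then $|T_v|\le4c^4$.

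Fix an edge $e=(u,v)$, and let $\Gamma$ be the set of colors spread at $v$. Choose sets $J_{\gamma,j}\in\cC_{v,\gamma}$, for $\gamma\in\Gamma$ and $j\in[c+1]$, one at a time, each disjoint from all the earlier ones. This is possible because the sets already chosen cover at most $c(c+1)\cdot2c\le4c^3$ labels.

Take the map $y$ from Lemma~\ref{lem:sphere} and apply Lemma~\ref{lem:bu} with $\lambda=\nu$. We obtain a point $w$, a color $\gamma$, thresholds $\tau,\tau'\in(-1,1)$, and vectors $f,g\in\cF_u$ of color $\gamma$ such that
\[
f(a)=1\iff y(w)_a>\tau,\qquad g(a)=1\iff y(w)_a<-\tau' .
\]
If $f(a)=g(a)=1$ then $\tau<y(w)_a<-\tau'$. If $f(a)=g(a)=-1$ then $-\tau'\le y(w)_a\le\tau$. In both cases $a$ is fractional, so there are at most $2c$ such labels. The first case requires $\tau<-\tau'$ and the second requires $\tau\ge-\tau'$, so only one of them can occur. Hence the set where $f$ and $g$ agree is a witness for $(u,\gamma)$.

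Suppose that $\gamma\in\Gamma$. By Lemma~\ref{lem:sphere}(ii), there are $j$ and $\zeta$ such that $f=\zeta$ and $g=-\zeta$ throughout $\phi_e^{-1}(J_{\gamma,j})$. Whichever sign Claim~\ref{clm:constant} gives for $J_{\gamma,j}$, one of $f$ and $g$ contradicts that claim. So $\gamma$ is not spread at $v$.

Since $(u,\gamma)$ has a witness, $\phi_e(B_{u,\gamma})$ belongs to $\cC_{v,\gamma}$ and therefore meets $T_{v,\gamma}$. Thus $\phi_e(B_u)\cap T_v\ne\emptyset$ for every edge. Apply Lemma~\ref{lem:lists} with $p=1$, $b=2c^2$ and $t=4c^4$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:np}:} Given a 3SAT formula of size $n$, take $\Phi$ from Theorem~\ref{thm:nplc} and set $c=\lfloor\sqrt{\log n/\log\log n}\rfloor$. By~\eqref{eq:size},
\[
\log N=O(\log|E|+c\log R+c^2\log L)=O(\log n),
\]
and $H$ is constructed deterministically in polynomial time. The bound on $N$ also gives $\varepsilon_0\sqrt{\log N/\log\log N}\le c$ for a suitable constant $\varepsilon_0>0$.

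If the formula is satisfiable, then $H$ is $2$-colorable by Lemma~\ref{lem:complete}. Otherwise $\val(\Phi)\le(\log n)^{-4}<1/(8c^6)$, and $H$ is not $c$-colorable by Lemma~\ref{lem:npsound}. The supposed coloring algorithm would therefore decide 3SAT in polynomial time.\qed

\appendix
\section{The Label Cover Instances}\label{app:lc}

We derive the two statements of Section~2.1 from their sources. In both derivations we may delete from $\Sigma_u$ any label that some edge at $u$ fails to map into the label set of $V$. This preserves completeness and cannot raise the value. If a label set becomes empty, the formula is unsatisfiable. We then output a star whose center lies in $V$ and whose leaves each have one label, with distinct projections. This instance is vacuously smooth, and its value is the reciprocal of the number of leaves, which we choose to meet the required soundness.

\medskip
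\noindent\textbf{Proof of Theorem~\ref{thm:smoothlc}:} We use~\cite[Theorem 7.2]{KS14}, which is restated in~\cite[Section 2]{Var15} with the names of the two sides exchanged. It gives a deterministic quasi-polynomial time reduction from 3SAT to a biregular instance of the following kind. The labels of $U$ and $V$ are square matrices over $\mathbb{F}_2$ of dimension $(\log n)^{O(1)}$, the maps $\phi_e$ are linear, and each $u\in U$ carries a system of homogeneous linear equations. Call a matrix \emph{valid} at $u$ if it is symmetric, satisfies this system, and has last diagonal entry $1$. For some $k\ge2$ and $\delta_0\le2^{-(\log n)^{\Omega(1)}}$, the following hold.
\begin{itemize}
\item If the formula is satisfiable, then all edges are satisfied by a labeling with matrices of the form $xx^{\mathsf T}$ that are valid on $U$.
\item Otherwise, no labeling with symmetric matrices of rank at most $k$ that are valid on $U$ satisfies a $\delta_0$ fraction of the edges.
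\item For each $u$ and each non-zero symmetric $M$ of rank at most $k$, at most a $\delta_0/2$ fraction of the edges $e$ at $u$ have $\phi_e(M)=0$.
\end{itemize}
Restrict both sides to matrices of the form $xx^{\mathsf T}$, keep only the valid ones on $U$, and delete labels as described above. The first two items give completeness and soundness. The difference of two distinct labels of $u$ is non-zero, symmetric, and of rank at most $2$. By linearity, the third item gives smoothness.\qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:nplc}:} For any $\rho=\rho(n)>0$, the main theorem of~\cite{MR10} reduces 3SAT to Label Cover of size $n^{1+o(1)}\mathrm{poly}(1/\rho)$, with perfect completeness and soundness $\rho$. Its alphabets satisfy $\log R\le\mathrm{poly}(1/\rho)$ and $\log L=O(\log(1/\rho))$. Take $\rho=(\log n)^{-\beta}$, with $\beta>0$ a constant small enough that $\log R\le\sqrt{\log n}$.

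By~\cite{DS14}, the $k$-fold parallel repetition of a projection game of value at most $\rho$ has value at most
\[
\left(\frac{2\sqrt\rho}{1+\rho}\right)^{k/2}\le(4\rho)^{k/4}.
\]
For the constant $k=\lceil20/\beta\rceil$ and large $n$, this is at most $(\log n)^{-4}$. Repetition preserves perfect completeness, keeps the size polynomial, and multiplies $\log R$ and $\log L$ by $k$.\qed

\end{document}
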